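\documentclass[11pt,reqno]{amsart}
\usepackage{amsfonts,amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{definition}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\str}{\operatorname{str}}
\newcommand{\ori}[1]{\langle #1\rangle}

\title[Projective covers and the branching problem]{Projective covers and the Gelfand--Tsetlin branching problem for classical Lie supergroups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We solve the branching problem for the pairs $GL(m|n)\supset GL(m|n-1)$ and $OSp(m|2n)\supset OSp(m-1|2n)$. For every finite dimensional irreducible module, of any degree of atypicality, we find the indecomposable summands of the restriction, their heads and socles, and all their composition factors. Each summand is a quotient of a single projective cover, and all non-zero multiplicities are powers of $2$. As an application we determine the irreducible $GL(m|n)$-modules which have a Gelfand--Tsetlin basis.
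\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

In 1950 Gelfand and Tsetlin \cite{GT} wrote down explicit bases in the irreducible representations of the general linear and orthogonal groups. Behind their construction is the classical branching law. An irreducible module of $GL(n)$ or $O(n)$ restricts to $GL(n-1)$ or $O(n-1)$ as a sum of pairwise different irreducible modules, described by interlacing conditions.

For supergroups the corresponding pairs $(G,H)$ are
\begin{equation}\label{pairs}
(GL(m|n),\,GL(m|n-1)),\ n\ge1,\qquad (OSp(m|2n),\,OSp(m-1|2n)),\ m\ge1.
\end{equation}
Here the restriction of an irreducible module need not be completely reducible, and the branching problem has been solved for special classes of modules. Palev \cite{Pal} constructed Gelfand--Tsetlin bases in the so-called essentially typical $\mathfrak{gl}(m|n)$-modules. The covariant tensor modules were treated by Stoilova and Van der Jeugt \cite{SVdJ} and by Molev \cite{Mol}, and both constructions were extended by Futorny, Serganova and Zhang \cite{FSZ}. Necessary interlacing conditions and results on Kac modules can be found in \cite{GIW,CPT}. In the orthosymplectic case Coulembier \cite{Cou} studied the branching of spherical harmonics and observed the failure of complete reducibility.

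The irreducible characters are known by the work of Serganova, Brundan and Gruson--Serganova \cite{Ser,Bru,GS}. In principle they determine the composition factors of a restriction, but only through alternating sums, and they do not describe its structure as a module. As far as we know, for a general atypical module neither the indecomposable summands nor the socle of the restriction have been found.

We solve this problem using an idea of Sergeev and Veselov \cite{SV}. For the symmetric pair $(\mathfrak{gl}(n|2m),\mathfrak{osp}(n|2m))$ they looked for invariants of the subalgebra in the duals of projective covers, rather than in irreducible modules. The restriction of a Kac module is an induced module, so it is governed by the classical theory. A projective cover is built from Kac modules according to BGG reciprocity. In this way they matched each finite dimensional generalised eigenspace of the deformed Calogero--Moser integrals with a single projective cover.

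Up to a factor $GL(1)$ or $O(1)$ in the subgroup, the pairs (\ref{pairs}) are symmetric too. We apply the same approach to them, with an arbitrary irreducible $H$-module in place of the trivial one. It turns out that a projective cover of $G$ contains only one type of projective cover of $H$ in each block. This leads to the following main theorem. All modules in this paper are finite dimensional rational modules over $\mathbb C$, considered up to change of parity.

\begin{thm}\label{main}
Let $(G,H)$ be one of the pairs (\ref{pairs}) and let $L$ be an irreducible $G$-module.

$1)$ Every non-zero block component of $L|_H$ is indecomposable. Its head and socle are irreducible and isomorphic. In particular, $\dim\Hom_H(L,L')\le1$ for every irreducible $H$-module $L'$.

$2)$ These components and their heads are in explicit bijection with the strips admissible for the weight diagrams of $L$.

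$3)$ The multiplicity of an irreducible $H$-module in $L|_H$ is either $0$ or $2^c$, where $c$ is the number of circles in an explicit planar picture.
\end{thm}

The combinatorial terms are defined in section 2, and the precise form is Theorem \ref{precise}. In the linear case the block components are the generalised eigenspaces of the centre of $U(\mathfrak{gl}(m|n-1))$.

As corollaries we obtain a criterion for complete reducibility of $L|_H$, a formula without cancellations for the irreducible characters of $GL(m|n)$, and the following answer to the question of how far the construction of Gelfand and Tsetlin extends.

\begin{thm}\label{mainGT}
An irreducible $GL(m|n)$-module has a Gelfand--Tsetlin basis if and only if its cap diagram does not contain three disjoint objects, ordered from left to right, such that each outer one is a vertex $\circ$ or a cap, and the middle one is a vertex $\times$ or a cap.
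\end{thm}

We rely on the known description of the projective modules \cite{Bru,BS4,CDV,CH,ES}. The calculus of section 2 is the Temperley--Lieb calculus which Brundan and Stroppel \cite{BS2,BS4} developed for translation functors, together with its dotted version \cite{ES}. In the linear case our answer has the same shape as their description of projective functors applied to irreducible modules. What is new is that the restriction functor obeys this calculus. The proof of multiplicity one in the orthosymplectic case adapts the trick of Gelfand and Kazhdan \cite{GK}.

The paper is organised as follows. Section 2 contains the combinatorics. In section 3 we restrict Kac modules and projective covers of $GL(m|n)$. In section 4 we deal with $OSp(m|2n)$, where the universal orthogonal characters replace Kac modules. The main theorem is proved in section 5 and applied in section 6. In section 7 we work out two small examples.

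\section{Weight diagrams and strips}

We treat the two series (\ref{pairs}) in parallel and call them the \emph{linear} and the \emph{orthosymplectic} case. The set of \emph{vertices} is $\frac12\mathbb Z$ in the first case and $\frac12\mathbb Z_{\ge0}$ in the second. Two vertices at distance $\frac12$ are joined by an \emph{edge}. The integer and the non-integer vertices form two \emph{lines}. One of them, called \emph{lower}, will be used for $G$, and the other, called \emph{upper}, for $H$.

A \emph{weight} on a line assigns to each of its vertices a subset of $\{\vee,\wedge\}$, equal to $\{\vee\}$ for almost all vertices. In the orthosymplectic case the vertex $0$ may carry at most one symbol. We write $\circ$ for the empty subset and $\times$ for the full one. The \emph{size} of a vertex is the number of its symbols, and the collection of all sizes is the \emph{core} of the weight. Vertices of size $1$ are called \emph{free}.

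The \emph{cap diagram} $D(\lambda)$ of a weight $\lambda$ is drawn on its free vertices. Join two neighbouring vertices marked $\vee\wedge$ by a cap, disregard them, and repeat as long as possible. In the linear case this uses all free vertices marked $\wedge$. In the orthosymplectic case some of them may remain, to the left of all remaining $\vee$. We join them in pairs by \emph{dotted} caps, starting from the left, and if one is left over we attach to it a dotted vertical ray. All remaining $\vee$ get undotted rays.

The diagrams obtained in this way are exactly those with the following property, and $\lambda$ can be recovered from $D(\lambda)$.
\begin{itemize}
\item[$(*)$] There are finitely many caps and no crossings. Dots occur only in the orthosymplectic case, and only on caps and rays which are neither covered by a cap nor situated to the right of a ray.
\end{itemize}
Put
$$
d(\lambda)=\#\{\text{caps of }D(\lambda)\}+\#\{\text{vertices }\times\}.
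$$

An \emph{orientation} of $D(\lambda)$ is a weight with the core of $\lambda$ which has opposite symbols at the ends of each undotted cap, equal symbols at the ends of each dotted cap, $\vee$ on the undotted rays and $\wedge$ on the dotted ray. Let $\ori\lambda$ be the formal sum of all orientations. Among them $\lambda$ is the only one with the maximal sum of positions of the symbols $\wedge$. Hence the sums $\ori\lambda$ are linearly independent.

\begin{definition}
A \emph{strip} $t$ is a labelling of the edges by $0,1,2$ such that

$i)$ the sum of the labels at each vertex is at most $2$, and in the orthosymplectic case it is at most $1$ at the vertex $0$;

$ii)$ almost every lower vertex has label $1$ on the edge pointing to the origin and label $0$ on the other edge.
\end{definition}

The sums of the labels at the vertices define the \emph{lower} and the \emph{upper core} of $t$. These two cores determine $t$, since the labels can be computed one after another starting from the far right.

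The edges with label $1$ form finite chains. The ends of a chain are free, its inner vertices have size $2$, and each free vertex is the end of exactly one chain. We call a chain a \emph{lower arc}, an \emph{upper arc} or a \emph{through strand} according as both, none or one of its ends are lower. Thus an arc joins two neighbouring free vertices of its line.

We say that a lower weight $\lambda$ and an upper weight $\mu$ \emph{interlace} if, for each of the two symbols, the vertices carrying it can be split into pairs joined by edges. For $\vee$ we require that almost every lower vertex is paired with its neighbour nearer to the origin.

\begin{lemma}\label{inter}
The weights $\lambda$ and $\mu$ interlace if and only if their cores are the cores of a strip $t$, the two ends of each through strand of $t$ carry equal symbols, and the two ends of each arc carry opposite symbols.
\end{lemma}

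\begin{proof}
Write each symbol on the edges used in its pairing. The numbers of symbols on the edges form a strip. Along a chain the symbols alternate, because the inner vertices carry both of them. A through strand has an odd number of edges and an arc has an even number, which gives the conditions. Conversely, under these conditions we can write alternating symbols along the chains and both symbols on the edges with label $2$. This defines the two pairings.
\end{proof}

For $\lambda$ with the lower core of $t$, let $t_*\lambda$ be the sum of all weights with the upper core of $t$ which interlace with $\lambda$. Extend $t_*$ linearly and let $t^*$ be the transposed map.

Let $\mu$ have the upper core of $t$. Draw the chains of $t$ as disjoint curves between the two lines and put $D(\mu)$ on top. The resulting \emph{picture} consists of circles, of curves with at least one end on the lower line, and of curves with both ends at infinity. We call the latter \emph{long}.

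\begin{proposition}\label{TL}
If the picture contains a circle with an odd number of dots, or a long curve with an even number of dots, then $t^*\ori\mu=0$. Otherwise
$$
t^*\ori\mu=2^c\ori\lambda,
$$
where $c$ is the number of circles, and $D(\lambda)$ is obtained by erasing the circles and long curves and reducing the dots on each curve modulo $2$. The difference $d(\lambda)-d(\mu)$ is the number of long curves.

The same holds for $t_*$, with the roles of the two lines exchanged.
\end{proposition}

\begin{proof}
By Lemma \ref{inter} the map $t^*$ is a composition of two kinds of operations on the sequence of free vertices. For each upper arc we perform a \emph{contraction}, which deletes two neighbours if their symbols are opposite and gives zero otherwise. Then for each lower arc we perform an \emph{insertion} of $\vee\wedge+\wedge\vee$.

Apply them to the sum of the orientations of a diagram satisfying $(*)$. An insertion adds an undotted cap. For a contraction there are three cases.

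If the two neighbours are the ends of one cap, the cap disappears. It leaves the factor $2$ if it is undotted and $0$ if it is dotted.

If both neighbours carry rays, the rays disappear. They leave the factor $1$ if exactly one of them is dotted and $0$ otherwise.

In the remaining case two caps, or a cap and a ray, merge into one curve. The surviving orientations are the orientations of the new diagram, in which this curve is dotted if exactly one of the two old ones was. Let us check $(*)$. A merged cap covers only caps which were covered before, and a merged ray has moved only across such caps. So the other dots remain legal. If the merged curve is dotted, then one of its parts was uncovered and had no ray on its left, and the same is then true of the merged curve.

This proves the formula. Each insertion adds a cap, and each contraction removes a cap unless it produces a long curve. On the other hand, the edges with label $2$ and the through strands contain equally many lower and upper vertices $\times$. A lower arc contains one more upper $\times$ than lower ones, and an upper arc one fewer. Adding these contributions we get the statement about $d$. The argument for $t_*$ is the same.
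\end{proof}

\begin{definition}
A strip $t$ is \emph{admissible} for a lower weight $\lambda$ if it has the core of $\lambda$ as its lower core and each of its lower arcs is an undotted cap of $D(\lambda)$. In this case $t\lambda$ denotes the upper weight obtained by carrying the symbols of $\lambda$ along the through strands and writing $\vee\wedge$ at the ends of each upper arc.
\end{definition}

Deleting or inserting a neighbouring pair $\vee\wedge$ does not affect the rest of a cap diagram. So Proposition \ref{TL} gives the following.

\begin{corollary}\label{adm}
$1)$ If $t^*\ori\mu=2^c\ori\lambda$, then $t$ is admissible for $\lambda$.

$2)$ If $t$ is admissible for $\lambda$ and has $l$ lower and $u$ upper arcs, then
$$
d(t\lambda)=d(\lambda),\qquad t_*\ori\lambda=2^l\ori{t\lambda},\qquad t^*\ori{t\lambda}=2^u\ori\lambda .
$$
\end{corollary}

\section{Kac modules and projective covers for $(GL(m|n),GL(m|n-1))$}

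Let $\mathfrak g=\mathfrak{gl}(m|n)=\mathfrak g_{-1}\oplus\mathfrak g_0\oplus\mathfrak g_1$, and let $\mathfrak h=\mathfrak{gl}(m|n-1)$ be obtained by deleting the last row and column. The irreducible $G$-modules $L(\lambda)$ are labelled by pairs of non-increasing integer sequences $\lambda=(\lambda_1,\dots,\lambda_m\,|\,\lambda_{m+1},\dots,\lambda_{m+n})$. Let $P(\lambda)$ be the projective cover of $L(\lambda)$ and
$$
K(\lambda)=U(\mathfrak g)\otimes_{U(\mathfrak g_0\oplus\mathfrak g_1)}L^{(0)}(\lambda)
$$
the Kac module. Put
\begin{equation}\label{xy}
x_i=i-\lambda_i-\frac{m-n+1}2,\qquad y_j=\lambda_{m+j}-j+\frac{m+n+1}2,
\end{equation}
where $1\le i\le m$ and $1\le j\le n$. The lower line is $\mathbb Z+\frac{m+n+1}2$. We identify $\lambda$ with the weight in which a vertex carries $\wedge$ if it is one of the $x_i$, and carries $\vee$ if it is none of the $y_j$. The same formulas with $n-1$ in place of $n$ put the highest weights of $H$ on the upper line. We use the letters $L,K,P$ for both groups.

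We need two known facts.

(L1) Two irreducible modules have the same central character if and only if their weights have the same core \cite{Serg}.

(L2) The module $P(\lambda)$ has a Kac flag, and the multiplicity of $K(\nu)$ in it equals $[K(\nu):L(\lambda)]$ (BGG reciprocity \cite{Zou}). This number is $1$ if $\nu$ is an orientation of $D(\lambda)$, and $0$ otherwise. This is Brundan's theorem \cite{Bru} in the form given in \cite{BS4}, with the number line reflected and the two symbols exchanged.

As in \cite{SV}, the starting point is that the restriction of a Kac module is an induced module.

\begin{lemma}\label{kac}
The module $K(\lambda)|_H$ has a Kac flag. It contains $K(\mu)$ once if $\lambda$ and $\mu$ interlace, and does not contain it otherwise.
\end{lemma}

\begin{proof}
We have $\mathfrak g_{-1}=\mathfrak h_{-1}\oplus\mathfrak u$, where $\mathfrak u$ is spanned by the $E_{m+n,i}$ with $i\le m$. The commutator $[\mathfrak h_1,\mathfrak u]$ lies in $\mathfrak g_0$ and commutes with $\mathfrak u$. So the subspace $E=\Lambda(\mathfrak u)L^{(0)}(\lambda)$ is stable under $\mathfrak h_0\oplus\mathfrak h_1$, and $\mathfrak h_1$ lowers the degree in $\mathfrak u$. By the PBW theorem $K(\lambda)|_H$ is induced from $E$. Hence it has a Kac flag with one factor for each irreducible $\mathfrak h_0$-summand of $E$.

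By the Pieri rule and the classical branching law these summands occur once each, and their highest weights are given by
$$
\lambda_i-\mu_i\in\{0,1\}\quad(i\le m),\qquad \lambda_{m+j}\ge\mu_{m+j}\ge\lambda_{m+j+1}\quad(j<n).
$$
In the coordinates (\ref{xy}), with primes for $\mu$, this reads
$$
x_i'=x_i\pm\tfrac12,\qquad y_1>y_1'>y_2>\dots>y'_{n-1}>y_n .
$$
The first condition says that the vertices carrying $\wedge$ can be paired. The second says that the vertices not carrying $\vee$ are alternately lower and upper, the extreme ones being lower. This is exactly the condition for the required pairing of the vertices carrying $\vee$.
\end{proof}

The proof also shows that if two weights interlace and one of them is a highest weight for its group, then so is the other.

\begin{proposition}\label{GL}
Let $\lambda$ and $\mu$ be highest weights of $G$ and $H$.

$a)$ The module $P(\lambda)|_H$ is projective. The multiplicity of $P(\mu)$ in it is $2^c$ if $t_*\ori\lambda=2^c\ori\mu$ for some strip $t$, and $0$ otherwise.

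$b)$ The multiplicity $[L(\lambda)|_H:L(\mu)]$ is $2^c$ if $t^*\ori\mu=2^c\ori\lambda$ for some strip $t$, and $0$ otherwise.

$c)$ $\dim\Hom_H(L(\lambda),L(\mu))\le1$.
\end{proposition}

\begin{proof}
The projective modules are the direct summands of modules induced from $\mathfrak g_0$. By the PBW theorem the restriction of such an induced module is filtered by modules induced from $\mathfrak h_0$, so it is projective. By (L2) and Lemma \ref{kac} the Kac multiplicities of $P(\lambda)|_H$ are the coefficients of $\sum_t t_*\ori\lambda$. Now $a)$ follows from Proposition \ref{TL} and the linear independence of the $\ori\mu$.

To prove $b)$, fix $\mu$ and put $z_\kappa=[L(\kappa)|_H:L(\mu)]$. We compute $[K(\nu)|_H:L(\mu)]$ in two ways, using (L2) both times. By Lemma \ref{kac} it is the coefficient of $\nu$ in $\sum_t t^*\ori\mu$. By a composition series of the $G$-module $K(\nu)$ it is the coefficient of $\nu$ in $\sum_\kappa z_\kappa\ori\kappa$. Thus
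$$
\sum_\kappa z_\kappa\ori\kappa=\sum_t t^*\ori\mu .
$$
Keep only the terms with the core of $\lambda$. On the right at most one strip remains, so the sum is finite. Since $z_\kappa\ge0$, the sum on the left is finite too, and we can compare the coefficients of $\ori\lambda$.

Finally, $\Hom_H(L(\lambda),L(\mu))$ embeds in $\Hom_H(K(\lambda),L(\mu))$. The dimension of the latter space is at most the multiplicity of $K(\mu)$ in the Kac flag, which is at most $1$.
\end{proof}

\section{Projective covers for $(OSp(m|2n),OSp(m-1|2n))$}

Let $V=\mathbb C^{m|2n}$ be the standard module of $G$, whose underlying group is $O(m)\times Sp(2n)$. Let $H$ be the stabiliser of an even vector $e$ with $(e,e)=1$. We fix the parity on all modules by requiring that $-1\in Sp(2n)$ acts as the parity operator.

Put $\delta=m-2n$. To a partition $\alpha$ with transpose $\alpha'$ assign the set
$$
X(\alpha)=\{\delta/2+i-1-\alpha_i'\mid i\ge1\}.
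$$
The lower line consists of the non-negative elements of $\mathbb Z+\delta/2$. A vertex $p>0$ carries $\vee$ if $p\in X(\alpha)$, and carries $\wedge$ if $-p\in X(\alpha)$. If $\delta$ is even, the vertex $0$ is $\circ$ when $0\notin X(\alpha)$, and otherwise it carries one of the two symbols, chosen freely. Thus $\alpha$ has one or two weights. In the second case their cap diagrams differ only by a dot on the curve starting at $0$. The same rule with $\delta-1$ in place of $\delta$ gives the upper weights.

Let $\Lambda$ be the ring of symmetric functions and $o_\alpha\in\Lambda$ the universal orthogonal characters \cite{KT}. We declare this basis orthonormal. Sending each weight of $\alpha$ to $o_\alpha$, we regard the sums $\ori\lambda$ as elements of $\Lambda$. Two weights of the same partition give the same element.

Let $\mathcal D_\delta$ be Deligne's category $\mathrm{Rep}(O_\delta)$, and let $F$ be the tensor functor from $\mathcal D_\delta$ to $G$-modules which sends the generating object to $V$ \cite{Del}. We use the following known facts.

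(O1) The split Grothendieck ring of $\mathcal D_\delta$ is identified with $\Lambda$ by sending the Schur functors of the generating object to the Schur functions. Then $\dim\Hom(X,Y)$ is the scalar product of the classes of $X$ and $Y$. The indecomposable objects are labelled by partitions, and the object $R(\lambda)$ whose partition has weight $\lambda$ has class $\ori\lambda$ \cite{CDV,CH}.

(O2) The functor $F$ is full \cite{LZ}. We have $FR(\lambda)=0$ if $d(\lambda)>n$. The modules $P(\lambda)=FR(\lambda)$ with $d(\lambda)=n$ are all the indecomposable projective $G$-modules, one for each such partition \cite{CH,ES}.

(O3) All irreducible $G$-modules are self-dual \cite{ES}.

The condition in (O2) is usually written by comparing $\#\text{caps}+\min(\#\circ,\#\times)$ with $\min(\lfloor m/2\rfloor,n)$. The two forms are equivalent, since $\#\circ-\#\times=\lfloor m/2\rfloor-n$.

For $d(\lambda)=n$ we denote the head of $P(\lambda)$ by $L(\lambda)$ and call $\lambda$ a \emph{weight of} $L(\lambda)$. So an irreducible module has one or two weights. The translation to highest weights is given in \cite{ES} and will not be needed. All this applies to $H$ as well.

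The tensor functor $\Res:\mathcal D_\delta\to\mathcal D_{\delta-1}$, which adds the unit object to the generator, corresponds under $F$ to the restriction to $H$. On $\Lambda$ it adds one variable equal to $1$. So it is given by the classical branching law
\begin{equation}\label{res}
\Res o_\alpha=\sum_{\alpha/\beta\ \text{horizontal strip}}o_\beta .
\end{equation}
In particular it is a bijection of $\Lambda$. Let $\Ind$ be the adjoint map, with values in infinite sums of the $o_\alpha$. The Frobenius reciprocity for $O(N)\supset O(N-1)$ with large $N$, and the decomposition of the functions on the sphere into harmonics, give
\begin{equation}\label{indres}
\Ind\Res x=x\sum_{j\ge0}o_{(j)},\qquad x\in\Lambda .
\end{equation}

\begin{lemma}\label{orth}
For a lower weight $\lambda$ and an upper weight $\mu$ of two partitions we have in terms of $\Lambda$
$$
\Res\ori\lambda=\sum_{\tilde\lambda}\sum_t t_*\ori{\tilde\lambda},\qquad \Ind\ori\mu=\sum_{\tilde\mu}\sum_t t^*\ori{\tilde\mu},
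$$
where $\tilde\lambda$ and $\tilde\mu$ run over the weights of these partitions.
\end{lemma}

\begin{proof}
The condition in (\ref{res}) is $\alpha_i'-\beta_i'\in\{0,1\}$ for all $i$. It says that $X(\beta)$ is obtained from $X(\alpha)$ by moving each point by $\pm\frac12$, almost all of them to the left. Equivalently, $X(\alpha)\cup X(\beta)\subset\frac12\mathbb Z$ splits into pairs of neighbours, and such a splitting is unique.

Fold the line at the origin. If $0$ is one of the points, mark it by $\vee$ or $\wedge$ according as its partner is positive or negative. We see that $o_\beta$ occurs in $\Res o_\alpha$ if and only if some weight of $\alpha$ interlaces with some weight of $\beta$, and that this pair of weights is then unique.

It remains to sum over the orientations. If a partition has two weights, the orientations of their diagrams correspond to each other under the change of the symbol at $0$. So together they list every weight of every partition involved exactly once.
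\end{proof}

\begin{proposition}\label{OSp}
Parts $a)$ and $b)$ of Proposition \ref{GL} hold for irreducible modules of $G$ and $H$ and their projective covers, where the equalities $t_*\ori\lambda=2^c\ori\mu$ and $t^*\ori\mu=2^c\ori\lambda$ are required for some choice of the weights $\lambda,\mu$ of the two modules.
\end{proposition}

\begin{proof}
Only one of the two lines contains $0$, so at most one of the two modules has two weights. The \emph{parity} of a weight, by which we mean the parity of the number of its free vertices marked $\wedge$, is the same for all orientations of a diagram. A strip shifts it by the number of its arcs. Two weights of one module have opposite parities, so at most one choice of weights can contribute.

By Lemma \ref{orth} and Proposition \ref{TL}, all indecomposable summands $R(\kappa)$ of $\Res R(\lambda)$ have $d(\kappa)\ge n$. Applying $F$ and (O2) we get $a)$.

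To prove $b)$, let $L=L(\lambda)$ and define a linear function $\ell$ on $\Lambda$ by
$$
\ell(X)=\dim\Hom_G(FX,L),\qquad X\in\mathcal D_\delta .
$$
If $\ell(R(\kappa))\ne0$, then $\Hom_G(P(\lambda),FR(\kappa))\ne0$. By fullness and (O1), the weights $\kappa$ and $\lambda$ then have the same core. Hence $\ell$ vanishes on all $o_\alpha$ with other cores. For $y\in\Lambda$ the sum $\Ind y$ has only finitely many terms with a given core, so $\ell(\Ind y)$ is defined. We claim that
\begin{equation}\label{frob}
\dim\Hom_H(FY,L)=\ell(\Ind Y),\qquad Y\in\mathcal D_{\delta-1}.
\end{equation}
Both sides are additive in $Y$ and $\Res$ is a bijection of $\Lambda$, so we may assume that $Y=\Res X$.

The symmetric superspace $G/H$ is the supersphere. Its algebra of functions is $S(V)/(q-1)$, where $q\in S^2V$ is the invariant quadratic element. Since $m\ge1$, the element $q$ is not a zero divisor. Therefore this algebra is the increasing union of the submodules $S^kV\oplus S^{k+1}V$. They are self-dual, and they are the images under $F$ of objects of class $\sum_{j\le k+1}o_{(j)}$. By the Frobenius reciprocity and (\ref{indres}),
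$$
\dim\Hom_H(FX,L)=\lim_{k\to\infty}\ell\Big(X\sum_{j\le k+1}o_{(j)}\Big)=\ell(\Ind\Res X).
$$
In the last step we used that all coefficients are non-negative and that the limit has finitely many terms with the core of $\lambda$. This proves (\ref{frob}).

Now take $Y=R(\mu)$. The left side of (\ref{frob}) is $[L|_H:L(\mu)]$. By Lemma \ref{orth} and Proposition \ref{TL}, $\Ind Y$ is a sum of terms $2^c\ori\kappa$ with $d(\kappa)\ge n$. For such $\kappa$ the module $FR(\kappa)$ is either zero or $P(\kappa)$. So $\ell(R(\kappa))$ is $1$ if $\kappa$ is a weight of $L$, and $0$ otherwise. This gives $b)$.
\end{proof}

In the absence of Kac modules, multiplicity one needs a separate argument.

\begin{proposition}\label{one}
For irreducible modules $L$ of $G$ and $L'$ of $H$ we have
$$
\dim\Hom_H(L,L')=\dim\Hom_H(L',L)\le1 .
$$
\end{proposition}

\begin{proof}
The equality follows from (O3). Let $s\in O(m)$ be the reflection in $e$. It commutes with $H$, and together with the identity component it generates $G$.

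By the fullness of $F$ for $H$, the $H$-invariant polynomials on $\mathfrak g\cong\Lambda^2V$ are spanned by products of the functions $\str Z^j$ and $(e,Z^je)$ of $Z\in\mathfrak g$. These functions vanish for odd $j$ and are invariant under $s$. The symmetrisation $S(\mathfrak g)\to U(\mathfrak g)$ is $G$-equivariant and transforms $Z\mapsto-Z$ into the principal anti-automorphism $u\mapsto u^*$. Hence every $H$-invariant linear form $f$ on $U(\mathfrak g)$ satisfies
\begin{equation}\label{sym}
f(u^*)=f(u)=f(sus).
\end{equation}

By (O3) the modules $L$ and $L'$ have non-degenerate invariant bilinear forms, which are supersymmetric up to sign. We denote the adjoint operators by a star. This agrees with the notation $u^*$, and $s^*=s$. Let $B\in\End_H(L)$. Applying (\ref{sym}) to the forms $\str(Bu)$ and $\str(sBu)$ we get
$$
\str(B^*u)=\str(Bu^*)=\str(Bu),
$$
$$
\str(B^*su)=\str(sBu^*)=\str(sBsus)=\str(Bsu).
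$$
By Burnside's theorem the operators $u$ and $su$ span $\End L$. Thus $B^*=B$.

Let $\varphi,\psi\in\Hom_H(L',L)$ be non-zero. Taking $B=\varphi\psi^*$ we obtain $\varphi\psi^*=\pm\psi\varphi^*$. Since $\varphi^*$ and $\psi^*$ are surjective, $\varphi$ and $\psi$ have the same image. By Schur's lemma they are proportional.
\end{proof}

\section{Proof of the main theorem}

We now consider both series together. In the linear case an irreducible module has just one weight. The following is the precise form of Theorem \ref{main}.

\begin{thm}\label{precise}
For every irreducible $G$-module $L$ we have
$$
L|_H=\bigoplus_{\lambda,\,t}N(\lambda,t),
$$
where $\lambda$ runs over the weights of $L$ and $t$ over the strips admissible for $\lambda$. The summands lie in different blocks.

The module $N(\lambda,t)$ is indecomposable, with head and socle isomorphic to $L(t\lambda)$. Its composition factors are the irreducible $H$-modules $L(\mu)$ such that $t^*\ori\mu=2^c\ori\lambda$ for some $c$, and the multiplicity of such a factor is $2^c$.
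\end{thm}

\begin{proof}
Two irreducible $H$-modules can lie in the same block only if they have weights with the same core and the same parity. In the linear case this follows from (L1), the parity being determined by the core. In the orthosymplectic case it follows from (O1) and the fullness of $F$, since otherwise there are no homomorphisms between their projective covers.

Let $\lambda$ be a weight of $L$ and $t$ a strip whose lower core is the core of $\lambda$. This pair determines a core and a parity of upper weights, namely the upper core of $t$ and the parity of $\lambda$ shifted by the number of arcs. Let $N(\lambda,t)$ and $Q(\lambda,t)$ be the corresponding direct summands of $L|_H$ and $P(\lambda)|_H$.

Different pairs correspond to disjoint sets of blocks. Indeed, a strip is determined by its cores. If $L$ has two weights, then they have opposite parities, while the upper line does not contain $0$, so that each irreducible $H$-module has only one weight.

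By part $b)$ of Propositions \ref{GL} and \ref{OSp}, the module $L|_H$ is the sum of the $N(\lambda,t)$, and their composition factors are as stated. By the first part of Corollary \ref{adm}, $N(\lambda,t)=0$ unless $t$ is admissible for $\lambda$. If $t$ is admissible, the second part shows that $L(t\lambda)$ is defined and is a composition factor, so $N(\lambda,t)\neq0$.

Let $t$ be admissible, with $l$ lower arcs. By part $a)$ of the same propositions and Corollary \ref{adm},
$$
Q(\lambda,t)\cong P(t\lambda)^{\oplus2^l}.
$$
Since $N(\lambda,t)$ is a quotient of $Q(\lambda,t)$, its head is a sum of copies of $L(t\lambda)$. By Proposition \ref{GL}$\,c)$ or Proposition \ref{one} there is only one copy. Hence $N(\lambda,t)$ is indecomposable.

Finally, there is a duality which fixes all irreducible modules and commutes with the restriction. It is the contravariant duality in the linear case and the usual one in the orthosymplectic case. So $N(\lambda,t)$ is self-dual, and its socle is isomorphic to its head.
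\end{proof}

\begin{corollary}\label{simple}
If $t$ has $u$ upper arcs, then $L(t\lambda)$ has multiplicity $2^u$ in $N(\lambda,t)$. The module $N(\lambda,t)$ is irreducible if and only if $u=0$.
\end{corollary}

\begin{proof}
The first claim follows from Corollary \ref{adm}. If $u=0$, then $t^*$ only inserts caps, so $t\lambda$ is the only solution $\mu$ of $t^*\ori\mu=2^c\ori\lambda$.
\end{proof}

\begin{remark}
Iterating the theorem we get a formula without cancellations for the character of any irreducible $GL(m|n)$-module:
$$
\operatorname{ch}L(\lambda)=\sum 2^{c_1+\dots+c_n}\,s_{\lambda^{(0)}}(z_1,\dots,z_m)\prod_{j=1}^n z_{m+j}^{|\lambda^{(j)}|-|\lambda^{(j-1)}|}.
$$
The sum is over the sequences $\lambda=\lambda^{(n)},\dots,\lambda^{(0)}$ of highest weights of the groups $GL(m|j)$ such that $t_j^*\ori{\lambda^{(j-1)}}=2^{c_j}\ori{\lambda^{(j)}}$ for some strips $t_j$. Here $s_{\lambda^{(0)}}$ is the character of $GL(m)$, and $|\lambda|$ is the sum of the coordinates of $\lambda$.
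\end{remark}

\section{Complete reducibility and Gelfand--Tsetlin bases}

An \emph{obstacle} of a weight $\lambda$ is a vertex $\circ$ or an undotted cap of $D(\lambda)$. We identify a cap with the interval between its ends. An obstacle is \emph{minimal} if it is a vertex $\circ$, or a cap all of whose inner vertices are $\times$. Every obstacle contains a minimal one.

For a strip $t$ and a lower vertex $i$ let $l_i$ and $r_i$ be the labels of the edges to the left and to the right of $i$, with $l_i=0$ if there is no such edge. We refer to the orthosymplectic case with odd $m$ as the \emph{odd case}.

\begin{lemma}\label{obst}
Let $t$ be admissible for $\lambda$. If $l_i=0$, then $\lambda$ has an obstacle in $[i,\infty)$. If $r_i=0$ and we are not in the odd case, then $\lambda$ has an obstacle in $(-\infty,i]$.
\end{lemma}

\begin{proof}
We prove the second claim, the first being its mirror image. Outside the odd case there is a lower vertex $j\le i$ with $l_j=0$. Take the largest one. If $j$ is $\circ$, we are done.

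Otherwise $r_j\ge1$, so $j<i$ and $l_{j+1}\ge1$. Since $r_j+l_{j+1}\le2$, we get $r_j=1$, and a chain starts at $j$ and goes to the right. It cannot pass $i$, because $r_i=0$. It cannot end at an upper vertex, by the maximality of $j$. So it is a lower arc, and hence an undotted cap of $D(\lambda)$.
\end{proof}

To construct admissible strips we use the following terms. A lower vertex \emph{leans left} if $r_i=0$ and \emph{leans right} if $l_i=0$. To \emph{close} a minimal obstacle means to give label $1$ to all edges inside it and label $0$ to the two edges adjacent to it from outside.

\begin{thm}\label{ss}
The restriction $L|_H$ fails to be completely reducible if and only if some weight of $L$ has a vertex $\times$ with an obstacle on its right and an obstacle on its left. In the odd case only the obstacle on the right is required.
\end{thm}

\begin{proof}
By Corollary \ref{simple} we have to decide when an admissible strip can have an upper arc. If an upper arc has ends $i+\frac12$ and $j-\frac12$, then $r_i=l_j=0$ and the lower vertices between $i$ and $j$ are $\times$. (In the odd case the vertex $i$ may be absent.) Lemma \ref{obst} gives the obstacles.

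Conversely, let $v$ be a vertex $\times$ with minimal obstacles $\beta_1<v<\beta_2$. Close $\beta_1$ and $\beta_2$ and put $l_v=r_v=1$. Let the lower vertices to the left of $\beta_1$ and those between $v$ and $\beta_2$ lean right, and let all the others lean left. Then $r_i$ and $l_{i+1}$ are both non-zero only inside the closed caps, where they are equal to $1$. So we have a strip whose lower arcs are just the closed caps. It is admissible and has an upper arc at $v$.

In the odd case take for $v$ the leftmost vertex $\times$, and let all vertices to its left lean left. Then the upper vertex $0$ has size at most $1$, and the rest of the construction is the same.
\end{proof}

Consider now the linear case and the chain
$$
\mathfrak{gl}(m|n)\supset\mathfrak{gl}(m|n-1)\supset\dots\supset\mathfrak{gl}(m)\supset\mathfrak{gl}(m-1)\supset\dots\supset\mathfrak{gl}(1).
$$
The centres of the corresponding enveloping algebras generate the commutative Gelfand--Tsetlin algebra. We say that a module \emph{has a Gelfand--Tsetlin basis} if all generalised eigenspaces of this algebra in it are one-dimensional.

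A \emph{bad triple} of a weight is a triple $\beta_1<\gamma<\beta_2$ of disjoint objects, where $\beta_1,\beta_2$ are obstacles and $\gamma$ is a vertex $\times$ or a cap. Theorem \ref{mainGT} says that $L(\lambda)$ has a Gelfand--Tsetlin basis if and only if $\lambda$ has no bad triples.

\begin{proof}[Proof of Theorem \ref{mainGT}]
We use induction on $n$. For $n=0$ there are no obstacles, and the claim is classical. Let $n\ge1$. If $L(\lambda)|_H$ is not completely reducible, then by Corollary \ref{simple} it has a repeated composition factor, so there is no Gelfand--Tsetlin basis. If it is completely reducible, its summands $L(t\lambda)$ have different central characters. Then $L(\lambda)$ has such a basis if and only if all of them have one.

Suppose that $\lambda$ has a bad triple. If $\gamma$ is a vertex $\times$, we apply Theorem \ref{ss}. If $\gamma$ is a cap, close a minimal obstacle $\beta\subseteq\gamma$, and let all other lower vertices lean towards $\beta$. We get an admissible strip $t$ without upper arcs. The weight $t\lambda$ is obtained from $\lambda$ by deleting $\beta$ if it is $\circ$, and by replacing $\beta$ with a string of vertices $\times$ if it is a cap. In both cases $t\lambda$ has a bad triple. By induction $L(\lambda)$ has no Gelfand--Tsetlin basis.

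Suppose now that $\lambda$ has no bad triples. By Theorem \ref{ss} no admissible strip $t$ has upper arcs. It remains to show that $\mu=t\lambda$ has no bad triples. Assume that $\beta_1<\gamma<\beta_2$ is one.

Call the chains of $t$ and its edges with label $2$ \emph{components}. They are disjoint intervals. We attach to $\gamma$ an object $\gamma'$ of $\lambda$ as follows.
\begin{itemize}
\item If $\gamma$ is a cap, $\gamma'$ is the cap of $\lambda$ joined to it by two through strands.
\item If $\gamma$ is a vertex $\times$ on a lower arc, $\gamma'$ is this arc, which is a cap of $\lambda$.
\item If $\gamma$ is a vertex $\times$ on a through strand or on an edge with label $2$, this component also contains a lower vertex $\times$, which we take as $\gamma'$.
\end{itemize}
Let $C$ be the component containing the left end of $\gamma$. It also contains the left end of $\gamma'$. We claim that $\lambda$ has an obstacle to the left of $C$.

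If $\beta_1$ is a vertex $\circ$ at $i+\frac12$, then $r_i=0$ and $C$ lies to the right of $i+\frac12$, so Lemma \ref{obst} applies. If $\beta_1$ is a cap whose right end is not on $C$, then the corresponding cap of $\lambda$ lies to the left of $C$. If $\beta_1$ is a cap whose right end $i+\frac12$ is on $C$, then $C$ is a through strand going from this point to the right. So $r_i=0$, and Lemma \ref{obst} applies again.

By symmetry $\lambda$ also has an obstacle to the right of $\gamma'$. So it has a bad triple, which is a contradiction.
\end{proof}

\begin{remark}
A typical weight has no caps. For such a weight the criterion says that no $x_i$ lies between $y_n$ and $y_1$, which is Palev's condition of essential typicality \cite{Pal}.
\end{remark}

\section{Examples for $GL(2|2)$ and $OSp(3|2)$}

Let $G=GL(2|2)$ and $\lambda=(0,0\,|\,1,0)$. The vertices $-\frac12,\frac12,\frac32,\frac52$ carry $\vee,\wedge,\times,\circ$, and all the others carry $\vee$. There is one cap, so $L(\lambda)$ is atypical. The vertex $\times$ has obstacles on both sides, so the restriction to $GL(2|1)$ is not completely reducible.

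By Lemma \ref{obst} an admissible strip is determined by its labels at $\frac12$ and $\frac32$. There are five such strips.
$$
\begin{array}{c|c|c|c|c}
(l,r)\text{ at }\frac12&(l,r)\text{ at }\frac32&t\lambda\text{ at }0,1,2&\text{head}&\dim N(\lambda,t)\\[2pt] \hline
(1,0)&(2,0)&\times\ \times\ \circ&(0,0\,|\,1)&4\\
(1,0)&(1,1)&\times\ \vee\ \wedge&(0,-1\,|\,1)&12\\
(1,0)&(0,2)&\times\ \circ\ \times&(0,-1\,|\,0)&8\\
(0,1)&(1,1)&\vee\ \times\ \wedge&(-1,-1\,|\,1)&1\\
(0,1)&(0,2)&\vee\ \wedge\ \times&(-1,-1\,|\,0)&3
\end{array}
$$
Only the second strip has an upper arc. The corresponding summand has the composition factors $L(0,-1\,|\,1)$ twice, $L(0,0\,|\,0)$ and $L(0,-2\,|\,2)$, of dimensions $3,3,1,5$. The total dimension is $28$. This agrees with (L2), by which the $32$-dimensional module $K(\lambda)$ has just one more composition factor, the $4$-dimensional module $L(-1,-2\,|\,2,2)$.

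Let now $G=OSp(3|2)$, so that $\delta=1$. The partition $(2)$ has $\times$ at $\frac12$, $\circ$ at $\frac32$ and $\vee$ elsewhere. It labels the $12$-dimensional traceless part of $S^2V$, which is irreducible and projective. There are two admissible strips, with $(l,r)=(0,2)$ and $(1,1)$ at the vertex $\frac12$.

The first gives the standard $4$-dimensional module of $OSp(2|2)$. The second has an upper arc joining $0$ and $1$. Its composition factors are $L(\vee\wedge\vee\vee\dots)$, which is the trivial module and occurs twice, and the $6$-dimensional module $L(\vee\vee\wedge\vee\dots)$. So this summand is the $8$-dimensional projective cover of the trivial module, in agreement with the failure of complete reducibility found in \cite{Cou}.

\section{Concluding remarks}

We have found the head, the socle and the composition factors of each summand $N(\lambda,t)$, but not its lattice of submodules. In view of \cite{BS2,BS4} it is natural to expect that in the linear case each block component of the restriction functor is a projective functor in the sense of Brundan and Stroppel. One would also expect the endomorphism algebra of $N(\lambda,t)$ to be a tensor power of the dual numbers, with one factor for each upper arc. The same algebras are discussed in \cite{SV} in connection with the deformed Calogero--Moser integrals. We have not proved these statements.

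Theorem \ref{mainGT} tells us when a Gelfand--Tsetlin basis exists, and Theorem \ref{precise} labels its vectors. It would be interesting to extend the explicit formulas of \cite{Pal,SVdJ,FSZ} for the action of the generators to this whole class of modules.

The proofs used only the characters of the projective modules and a multiplicity one property. This suggests trying the same approach for the queer and periplectic supergroups.

\end{document}
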